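\documentclass{amsart}
\usepackage{a4wide,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\e}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ent}{Ent}

\title[Keller-Segel relaxation at critical mass]{Relaxation rates and a universal scaling law for the Keller-Segel equation at critical mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the long-time behavior of every nonnegative solution of the planar Keller-Segel equation with mass $8\pi$. No symmetry, moment, entropy or smallness condition is imposed. The solution approaches a single steady state with time-dependent scale and center, and both parameters are given explicitly by the maximum of the linear heat flow of the initial datum. This yields the exact basin of attraction of each steady state, as well as necessary and sufficient conditions for blow-up in infinite time and for spreading. The proof combines algebraic and differential relations between an energy gap, a dissipation and a squared distance, all localized at the parabolic scale.

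\vskip5pt\noindent
\textsc{Keywords.} gradient flow, Keller-Segel equation, critical mass, relaxation rates

\vskip5pt\noindent
\textsc{AMS subject classifications.} 35B40, 35K55, 35Q92
\end{abstract}
\maketitle

\section{Introduction}

We study the parabolic-elliptic Keller-Segel equation in the plane,
\begin{equation}\label{KS}
u_t=\Delta u-\Div(u\nabla\Phi_u),\qquad \nabla\Phi_u:=-\frac1{2\pi}\frac{x}{|x|^2}*u,\qquad u(0)=u_0,
\end{equation}
for data of critical mass:
\begin{equation}\label{data}
u_0\in L^1(\R^2),\qquad u_0\ge0,\qquad \int u_0\ud x=8\pi.
\end{equation}
By a theorem of Wei \cite{W}, such data generate a unique global mild solution $u\in C([0,\infty);L^1)$. It conserves mass, and it is smooth, positive and bounded on $[t_0,t_1]\times\R^2$ whenever $0<t_0<t_1<\infty$ (see \cite{N}).

Equation \eqref{KS} is the Wasserstein gradient flow of the free energy
\[
E(f):=\int f\log f\ud x+I(f),\qquad I(f):=\frac1{4\pi}\iint\log|x-y|\,f(x)f(y)\ud x\ud y.
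\]
At mass $8\pi$, the minimum of $E$ is $m_0:=8\pi(\log8-1)$, and the minimizers \cite{CL} are the \emph{bubbles}
\[
\K:=\{U_{\ell,b}:\ \ell>0,\ b\in\R^2\},\qquad U_{\ell,b}(x):=\frac{8\ell^2}{(\ell^2+|x-b|^2)^2}.
\]
They are steady states of \eqref{KS}. Depending on the tail of $u_0$, solutions are known to concentrate, to converge to a bubble, or to oscillate. Our goal is one description which holds for all data \eqref{data}.

The description involves only the linear heat flow of $u_0$. Let $a(t)$ be any maximum point of $e^{t\Delta}u_0$, and define
\begin{equation}\label{law}
\e(t):=1-\frac t2\|e^{t\Delta}u_0\|_{L^\infty},\qquad L(t):=\log\frac1{\e(t)},\qquad \lambda^2(t):=\frac{4t\,\e(t)}{L(t)}.
\end{equation}
With $q_\tau(x):=1-e^{-|x|^2/4\tau}$ we have
\begin{equation}\label{epsmin}
\e(t)=\min_{a\in\R^2}\frac1{8\pi}\int q_t(x-a)u_0(x)\ud x.
\end{equation}
Hence $0<\e(t)<1$, and $\e(t)\to0$ as $t\to\infty$ for \emph{every} datum \eqref{data}.

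The proof is organized around three quantities, an energy gap, a dissipation and a squared distance:
\begin{align}
\E(f)&:=E(f)-m_0,\\
D(f)&:=\int 8|\nabla f^{1/4}|^2-f^{3/2}\ud x,\\
H_\tau(f)&:=\frac1{8\pi}\int4\tau\,q_\tau f\ud x.
\end{align}
The functional $D$ is the dissipation of the second Lyapunov functional of \eqref{KS}, found by Blanchet, Carlen and Carrillo \cite{BCC}. The functional $H_\tau$ is the squared Wasserstein distance from $f/8\pi$ to the Dirac mass at the origin, truncated at length $\sqrt\tau$. We compare densities in the Hellinger distance $d(f,g):=\|\sqrt f-\sqrt g\|_{L^2}$.

\begin{theorem}\label{main}
There is a universal constant $\e_0>0$ with the following property. Let $u$ solve \eqref{KS} with $u_0$ as in \eqref{data}. Then, at every time $t>0$ such that $\e(t)\le\e_0$,
\begin{gather}
\inf_{U\in\K}d^2(u(t),U)\les\e(t)L(t),\label{fast}\\
\|u(t)-U_{\lambda(t),a(t)}\|_{L^1}+\lambda^2(t)\|u(t)-U_{\lambda(t),a(t)}\|_{L^\infty}\les\frac{\log L(t)}{L(t)}.\label{slow}
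\end{gather}
The implicit constants do not depend on $u_0$.
\end{theorem}

Thus the solution relaxes to the family $\K$ at a rate which is algebraic in $\e$, and then moves along $\K$ according to \eqref{law}. The qualitative behavior can be read off from the truncated second moment
\[
V(R):=\int\min(|x|^2,R^2)\,u_0\ud x.
\]

\begin{corollary}\label{cor}
Let $u$ be as in Theorem \ref{main}.
\begin{itemize}
\item[(i)] We have
\[
\liminf_{t\to\infty}\frac8{\|u(t)\|_{L^\infty}}=\liminf_{R\to\infty}\frac{V(R)}{16\pi\log R},
\]
and the same holds for the upper limits. In particular, $\|u(t)\|_{L^\infty}\to\infty$ if and only if $V(R)/\log R\to0$, and $\|u(t)\|_{L^\infty}\to0$ if and only if $V(R)/\log R\to\infty$.
\item[(ii)] $u(t)\to U_{\ell,b}$ in $L^1$ if and only if $V(R)/\log R\to16\pi\ell^2$ and $b=\frac1{8\pi}\int xu_0\ud x$.
\item[(iii)] If $|x|^{2+2\kappa}u_0(x)\to A>0$ as $|x|\to\infty$, where $0<\kappa<1$, then
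\[
\lambda^2(t)=(1+o(1))\,\frac{A\,\Gamma(1-\kappa)}{8\kappa^2}\,\frac{(4t)^{1-\kappa}}{\log t}.
\]
\item[(iv)] If $V(R)=O(\log R)$, then $\inf_{U\in\K}\|u(t)-U\|_{L^1}=O(t^{-1/2}\log t)$.
\end{itemize}
\end{corollary}

The strategy comes from the work of De Luca, Goldman and Strani \cite{DGS} on Cahn-Hilliard fronts, which builds on Otto and Westdickenberg \cite{OW}. There, relations between $\E$, $D$ and $H$ show that $H$ stays bounded and that $\E\les H/t$. The parameter of the nearest ground state is then recovered from $H$. We prove the analogous bound $\E\les LH/t$, with the scale of the bubble in the role of the shift of the front. Three changes are needed.

First, the energy and the Wasserstein distance may be infinite or undefined for all times, so we localize at the parabolic scale. Second, the solution is not assumed to be near a ground state. The linearized coercivity estimates of \cite{DGS} are therefore replaced by global stability inequalities, for which we adapt arguments of Carlen \cite{C} and of Carlen and Figalli \cite{CF}. Third, a bound on $H$ does not identify the scale. We need that $H_{T-t}(u(t))$ is asymptotically \emph{conserved}. Testing \eqref{KS} against the backward heat kernel is an idea of Wei \cite{W}. The new point is Lemma \ref{lem:H}: up to a first moment, the error in this conservation law is governed by the \emph{smaller} of the distances of two particles from the center. Near a bubble this gains a factor $L$.

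Let us compare with earlier results. For data with finite second moment, Blanchet, Carrillo and Masmoudi \cite{BCM} proved concentration in infinite time. Stable examples with $\lambda^2(t)$ of order $1/\log t$ were constructed in \cite{GMa,DPDMW}, and Buseghin and Collot \cite{BC1,BC2} recently showed that this behavior is universal when the second moment is finite. Their law is the special case \eqref{finitevar} of Theorem \ref{main}.

For data with finite free energy and finite relative entropy $\int(\sqrt{u_0}-\sqrt U)^2U^{-1/2}\ud x$ with respect to some $U\in\K$, convergence to a bubble was proved in \cite{BCC}. Carlen and Figalli \cite{CF} obtained an algebraic rate of approach to $\K$ and the rate $(\log t)^{-1/2}$ for the limit itself. Carlen \cite{C} improved the former to $t^{-1/16}$ in $L^1$. These data satisfy $V(R)=O(\log R)$, so Corollary \ref{cor}(iv) raises the exponent to $1/2$, up to a logarithm. Further sufficient conditions for convergence are given in \cite{LNY1}, and oscillating solutions are constructed in \cite{NS,LNY2}.

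To our knowledge, no law for the scale was known for general data with infinite second moment, nor were the characterizations in Corollary \ref{cor}(i) and (ii). A law of a similar kind holds for equivariant harmonic map heat flow near a harmonic map \cite{GNT}. That result is perturbative and uses symmetry.

The remaining sections contain the following.
\begin{itemize}
\item Section \ref{sec:prelim} collects elementary properties of $H_\tau$ and a small-mass regularity lemma.
\item Section \ref{sec:static} relates $\E$ and $D$ to the distance from $\K$.
\item Section \ref{sec:relax} derives the differential relations and the relaxation estimate, Proposition \ref{prop:relax}.
\item Section \ref{sec:long} proves Theorem \ref{main} and Corollary \ref{cor}, and discusses the sharpness of the rates.
\end{itemize}

\medskip\noindent
\textbf{Notation.} The symbol $A\les B$ means $A\le CB$ with a universal constant $C$, and $A\sim B$ means $A\les B\les A$. In Sections \ref{sec:prelim}--\ref{sec:relax} the constants in $O(\cdot)$ are universal too. Integrals are over $\R^2$ unless stated otherwise, and we often omit $\mathrm dx$. We put $p:=u/8\pi$. When the integral converges, $\Phi_f:=-\frac1{2\pi}\log|\cdot|*f$. For densities of equal mass, $\Ent(f|g):=\int f\log(f/g)$.

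\section{Preliminaries}\label{sec:prelim}

For densities of mass at most $8\pi$, the Cauchy-Schwarz inequality gives $\|f-g\|_{L^1}\les d(f,g)$. For densities of equal mass, $\log s\ge2(1-s^{-1/2})$ gives
\begin{equation}\label{entd}
d^2(f,g)\le\Ent(f|g).
\end{equation}
Next, $4\tau q_\tau(x)=\int_0^{|x|^2}e^{-s/4\tau}\ud s\sim\min(|x|^2,\tau)$. Hence $H_\tau(f)$ is nondecreasing in $\tau$, while $H_\tau(f)/\tau$ is nonincreasing. By \eqref{epsmin},
\begin{equation}\label{epsmon}
\e(t)\text{ is nonincreasing and }t\e(t)\text{ is nondecreasing.}
\end{equation}

\begin{lemma}\label{lem:elem}
For nonnegative $f,g\in L^1$ and $\tau,\ell>0$, $b\in\R^2$,
\begin{align}
|H_\tau(f)^{1/2}-H_\tau(g)^{1/2}|&\le\tau^{1/2}d(f,g),\label{Hd}\\
|H_\tau(f(\cdot-b))^{1/2}-H_\tau(f)^{1/2}|&\le|b|&&\text{if }\textstyle\int f=8\pi,\label{Hb}\\
H_\tau(U_{\ell,b})\ge H_\tau(U_{\ell,0})&\sim\ell^2\log(1+\tau/\ell^2),\label{HU}\\
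H_\tau(U_{\ell,0})&=\ell^2\big(\log(\tau/\ell^2)+O(1)\big)&&\text{if }\ell^2\le\tau.\label{HU2}
\end{align}
\end{lemma}

\begin{proof}
The first two estimates follow from the triangle inequality in $L^2$. For \eqref{Hb} we also use that $(4\tau q_\tau)^{1/2}$ is $1$-Lipschitz, because $|x|^2e^{-|x|^2/4\tau}\le4\tau q_\tau(x)$. The inequality in \eqref{HU} is the Hardy-Littlewood rearrangement inequality. Finally,
\begin{equation}\label{tail}
\frac1{8\pi}\int_{\{|x-b|^2>s\}}U_{\ell,b}=\frac{\ell^2}{\ell^2+s},\qquad\text{so that}\qquad H_\tau(U_{\ell,0})=\int_0^\infty\frac{\ell^2e^{-s/4\tau}}{\ell^2+s}\ud s.
\end{equation}
Splitting the last integral at $s=\tau$ gives the remaining claims.
\end{proof}

We shall use the symmetrized weak form of \eqref{KS}. If $\varphi$ is smooth and $\varphi,\varphi_t,\nabla\varphi,\nabla^2\varphi$ are bounded, then
\begin{equation}\label{weak}
\ddt\int\varphi p=\int(\varphi_t+\Delta\varphi)p-2\iint\frac{(\nabla\varphi(x)-\nabla\varphi(y))\cdot(x-y)}{|x-y|^2}\,p(x)p(y).
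\end{equation}
Since $u\in C([0,\infty);L^1)$, this identity can be integrated from $t=0$.

The next lemma is a version of the small-mass regularity principle of Senba and Suzuki \cite{SS}. We include a proof of the linear bound that we need.

\begin{lemma}\label{lem:reg}
There is $m_1>0$ such that the following holds. If $t_0>r^2$ and $\int_{B_r(x_0)}u(t)\le m\le m_1$ for all $t\in[t_0-r^2,t_0]$, then $u(t_0,x_0)\les m r^{-2}$.
\end{lemma}

\begin{proof}
After scaling and translating, the cylinder is $[0,1]\times\overline{B_1}$ and $(t_0,x_0)=(1,0)$. We first observe that, for any subcylinder $C=(t_1-\rho^2,t_1]\times B_\rho(x_1)$,
\begin{equation}\label{lmp}
u\le4\rho^{-2}\text{ in }C\quad\Longrightarrow\quad u(t_1,x_1)\les m\rho^{-2}.
\end{equation}
Indeed, the total mass is $8\pi$, so $|\nabla\Phi_u|\les\rho^{-1}$ in the concentric cylinder of radius $\rho/2$. There we read \eqref{KS} as the linear equation $u_t-\Delta u+\nabla\Phi_u\cdot\nabla u-u\cdot u=0$, whose coefficients are bounded after rescaling. The local maximum principle \cite[Chapter VII]{Li} gives $u(t_1,x_1)\les\rho^{-4}\iint_Cu\le m\rho^{-2}$.

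Let $\delta(t,x):=\min(\sqrt t,1-|x|)$ and let $(t_1,x_1)$ maximize $\delta^2u$. Suppose the maximum exceeds $4$. Then $\rho:=u(t_1,x_1)^{-1/2}<\delta(t_1,x_1)/2$. In the corresponding cylinder $C$ we have $\delta\ge\delta(t_1,x_1)/2$, hence $u\le4\rho^{-2}$. Now \eqref{lmp} gives $1\les m$, which is false for small $m_1$. So $\delta^2u\le4$, and we conclude by \eqref{lmp} at the point $(1,0)$ with $\rho=1/2$.
\end{proof}

\section{Estimates for the energy and the dissipation}\label{sec:static}

This section does not involve the evolution. Let $\A$ be the class of densities $\sigma=v^4$, where $v\ge0$ is smooth and supported in $\overline{B_2}$, whose mass $M:=\int\sigma$ lies in $[4\pi,8\pi]$. The localized solution will belong to $\A$.

\begin{proposition}\label{prop:static}
There are $C,\delta_0>0$ such that every $\sigma\in\A$ satisfies $D(\sigma)\ge0$ and
\begin{equation}\label{lowerE}
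\inf_{U\in\K}d^2(\sigma,U)\le8\E(\sigma)+C(8\pi-M).
\end{equation}
If $D(\sigma)\le\delta_0$, there is a bubble $U_{\ell,b}$ with $\ell\les1$ such that
\begin{equation}\label{upperE}
d^2(\sigma,U_{\ell,b})\les\ell D(\sigma),\qquad \E(\sigma)\les\ell\log(2+\ell^{-1})D(\sigma)+\ell^2.
\end{equation}
\end{proposition}

We treat the two functionals separately and then combine the results.

\subsection{The energy gap}

We use the theorem of Gui and Moradifam \cite{GMo}. Let $\nu$ be the uniform probability measure on $\mathbb S^2$. If $w\in H^1(\mathbb S^2)$ and the measure $e^w\nu$ has barycenter $0\in\R^3$, then
\begin{equation}\label{GM}
\log\int e^w\ud\nu-\int w\ud\nu\le\frac18\int|\nabla w|^2\ud\nu.
\end{equation}
The following is Carlen's duality argument \cite{C}, with \eqref{entd} in place of Pinsker's inequality.

\begin{lemma}\label{lem:E}
Let $f\ge0$ be bounded and compactly supported, with mass $8\pi$. Then $\E(f)\le\Ent(f|U)$ for every $U\in\K$, and $\E(f)\ge\frac12d^2(f,U)$ for some $U\in\K$.
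\end{lemma}

\begin{proof}
Let $U=U_{\ell,b}$ and $w:=\Phi_f-\Phi_U$. Since the masses agree, $w$ is bounded and $\nabla w$ decays like $|x|^{-2}$. Hence $\int|\nabla w|^2=\int(f-U)w$. Using $\log U=\Phi_U+\log(8\ell^2)$ and $I(f)=-\frac12\int f\Phi_f$, we find
\begin{equation}\label{Eid}
\E(f)=\Ent(f|U)-\frac12\int|\nabla w|^2.
\end{equation}
This proves the first claim.

Set $W:=8\pi e^{\Phi_f}/\int e^{\Phi_f}$, which does not depend on $U$. Then $W=Ue^w/Z$ with $Z:=\frac1{8\pi}\int Ue^w$. Therefore
\[
\Ent(f|U)-\Ent(f|W)=\int f\,(w-\log Z)=\int|\nabla w|^2-\Ent(U|W),
\]
and \eqref{Eid} becomes
\begin{equation}\label{Eid2}
\E(f)=\Ent(f|W)+\frac12\int|\nabla w|^2-\Ent(U|W).
\end{equation}

Let $\Sigma:\R^2\to\mathbb S^2$ be the inverse stereographic projection. The conformal map $x\mapsto\Sigma((x-b)/\ell)$ sends $U/8\pi$ to $\nu$. By Hersch's lemma \cite{He}, any probability density on $\mathbb S^2$ is sent to one with barycenter $0$ by some M\"obius transformation. Up to a rotation, such a transformation is induced by a translation and a dilation of $\R^2$. So we can choose $(\ell,b)$ such that the image of $W$ has barycenter $0$.

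By conformal invariance of the Dirichlet integral, \eqref{GM} then reads $\Ent(U|W)\le\frac14\int|\nabla w|^2$. From \eqref{Eid2} and \eqref{entd} we obtain
\[
\E(f)\ge\Ent(f|W)+\Ent(U|W)\ge d^2(f,W)+d^2(U,W)\ge\tfrac12d^2(f,U).\qedhere
\]
\end{proof}

\subsection{The dissipation}

Here we use the theorem of Bianchi and Egnell \cite{BE} in $\R^4$. For $F\in\dot H^1(\R^4)$ there is a function $g(X)=\alpha(\beta^2+|X-X_0|^2)^{-1}$, with $\alpha\in\R$, $\beta>0$ and $X_0\in\R^4$, such that
\begin{equation}\label{BE}
\|\nabla(F-g)\|_{L^2}^2\les\|\nabla F\|_{L^2}^2-\frac{8\pi}{\sqrt6}\|F\|_{L^4}^2=:\delta(F).
\end{equation}
We lift $\sigma$ to $\R^4$ as in \cite{CF}, where the construction is credited to Bakry.

\begin{lemma}\label{lem:D}
Let $\sigma\in\A$. Then $D(\sigma)\ge0$. If $D(\sigma)\le\delta_0$ and $\delta_0$ is small enough, there is a bubble $U_{\ell,b}$ such that
\begin{equation}\label{Dest}
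\ell\les1,\qquad|b|\le2,\qquad d^2(\sigma,U_{\ell,b})+(8\pi-M)\les\ell D(\sigma),\qquad\int\sigma^{3/2}\les\ell^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: a normalized statement.} Let $v\ge0$ be smooth and compactly supported, with $\int|\nabla v|^2=4\pi$ and $M=\int v^4\le8\pi$. Put $D:=D(v^4)=32\pi-\int v^6$. We claim that $D\ge0$ and that, if $D$ is small, then
\begin{equation}\label{claimD}
d^2(v^4,U_{\beta,b})+(8\pi-M)\les D\qquad\text{for some }\beta\sim1\text{ and }b\in\R^2.
\end{equation}
For $(x,y)\in\R^2\times\R^2$ let $F(x,y):=v^2(x)/(1+v^2(x)|y|^2)$. Integration in $y$ gives
\begin{equation}\label{lift}
\int F^4\ud y=\frac\pi3v^6,\qquad\int|\nabla_yF|^2\ud y=\frac{2\pi}3v^4,\qquad\int|\nabla_xF|^2\ud y=\frac{4\pi}3|\nabla v|^2.
\end{equation}
Consequently
\[
\delta(F)+\frac{2\pi}3(8\pi-M)=\frac{32\pi^2}3\Big(1-\sqrt{1-D/32\pi}\Big).
\]
Both terms on the left are nonnegative. Thus $D\ge0$, and both terms are $O(D)$.

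Take $g$ from \eqref{BE}, write $X_0=(b,y_0)$, and set $G(x):=\beta^2+|x-b|^2$. Then
\[
\int g^4\ud y=\frac\pi3\frac{\alpha^4}{G^3},\qquad\int|\nabla_yg|^2\ud y=\frac{2\pi}3\frac{\alpha^2}{G^2}.
\]
For fixed $x$ we compare these norms with those in \eqref{lift}, using the triangle inequality in $L^2(\mathrm dy)$ and in $L^4(\mathrm dy)$. Integrating in $x$ and using \eqref{BE} and Sobolev's inequality, we get
\begin{equation}\label{two}
\big\|v^2-|\alpha|G^{-1}\big\|_{L^2}+\big\|v^{3/2}-|\alpha|G^{-3/4}\big\|_{L^4}\les D^{1/2}.
\end{equation}
Now $\|v^2\|_{L^2}^2=8\pi+O(D)$ and $\|G^{-1}\|_{L^2}^2=\pi/\beta^2$. Hence $|\alpha|=\sqrt8\beta(1+O(D^{1/2}))$. As $\sqrt{U_{\beta,b}}=\sqrt8\beta/G$, the inequality in \eqref{claimD} follows.

It remains to show that $\beta\sim1$. By \eqref{two} and Chebyshev's inequality, there is a point of $B_\beta(b)$ at which
\[
\big|v^2-|\alpha|G^{-1}\big|\les D^{1/2}\beta^{-1}\qquad\text{and}\qquad\big|v^{3/2}-|\alpha|G^{-3/4}\big|\les D^{1/2}\beta^{-1/2}.
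\]
At this point $G\sim\beta^2$. For small $D$ we thus have $v^2\sim\beta^{-1}$ and $v^{3/2}\sim\beta^{-1/2}$, which forces $\beta\sim1$.

\emph{Step 2: scaling.} Let $\sigma=v^4\in\A$ and $s:=4\pi/\int|\nabla v|^2$. Sobolev's inequality on $B_2$ and $M\ge4\pi$ give $s\les1$. The function $s^{1/2}v(sx)$ is normalized as in Step 1, and its dissipation is $sD(\sigma)$. Scaling back, we obtain a bubble with $\ell\sim s$ which satisfies the third estimate in \eqref{Dest}. Also $\int\sigma^{3/2}\le8\int|\nabla v|^2\les\ell^{-1}$.

If $|b|>2$, half of the mass of $U_{\ell,b}$ lies in a half-plane where $\sigma$ vanishes. Then $d^2(\sigma,U_{\ell,b})\ge4\pi$, which is impossible for small $\delta_0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:static}}

Let $\theta:=M/8\pi\in[\frac12,1]$ and $f:=\sigma/\theta$. Then $d(\sigma,f)\les8\pi-M$, and expanding $E(\theta f)$ gives
\begin{equation}\label{theta}
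\E(\sigma)=\theta\E(f)-\theta(1-\theta)I(f)+O(8\pi-M).
\end{equation}
Since $f$ is supported in $\overline{B_2}$, we have $I(f)\les1$. So \eqref{lowerE} follows from Lemma \ref{lem:E}.

Assume now $D:=D(\sigma)\le\delta_0$. Let $U=U_{\ell,b}$ be given by Lemma \ref{lem:D} and put $\Lambda:=\log(2+\ell^{-1})$. From $\E(f)\ge0$, Jensen's inequality and \eqref{Dest},
\[
-I(f)\le\int f\log f-m_0\le16\pi\log\Big(\frac1{8\pi}\int f^{3/2}\Big)-m_0\les\Lambda.
\]
By \eqref{theta}, \eqref{Dest} and Lemma \ref{lem:E}, it is enough to prove $\Ent(f|U)\les\ell\Lambda D+\ell^2$.

We have $\Ent(f|U)=\int U\psi(f/U)$, where
\[
\psi(s):=s\log s-s+1\les(\sqrt s-1)^2(1+\log_+s).
\]
The set $\{f/U\le e^{16\Lambda}\}$ therefore contributes at most $C\Lambda d^2(f,U)\les\ell\Lambda D$. For $s>e^{16\Lambda}$ we use $\psi(s)\les s^{5/4}\le\ell^4s^{3/2}$. Since $U\ges\ell^2$ on the support of $f$, the complementary set contributes at most
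\[
C\ell^4\int f^{3/2}U^{-1/2}\les\ell^3\int f^{3/2}\les\ell^2.
\]
This proves \eqref{upperE}.\qed

\section{The relaxation estimate}\label{sec:relax}

Equation \eqref{KS}, the function $\e$ and the estimates of Theorem \ref{main} are invariant under the change of variables $u\mapsto Tu(Tt,a+\sqrt Tx)$. We may therefore work at time $1$ and assume $a(1)=0$. In this section we write $\e,L,\lambda$ for $\e(1),L(1),\lambda(1)$, and we put $H(t,\tau):=H_\tau(u(t))$. The normalization gives
\begin{equation}\label{norm}
H(0,1)=4\e,\qquad\int xe^{-|x|^2/4}u_0\ud x=0.
\end{equation}
We assume that $\e$ is below a universal constant, which we decrease finitely many times.

\begin{proposition}\label{prop:relax}
There is a bubble $U_{\ell,b}$ such that
\begin{gather}
d^2(u(1),U_{\ell,b})\les\e L,\label{r1}\\
\Big|\frac{\ell^2}{\lambda^2}-1\Big|\les\frac{\log L}L,\qquad|b|\les\e L.\label{r2}
\end{gather}
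\end{proposition}

\subsection{Differential relations}

We begin with the squared distance. Let $\omega_\tau(x):=4\tau q_\tau(x)/|x|^2$. This function is radially decreasing, and $1-q_\tau\le\omega_\tau\le1$. Define
\[
Q(t,\tau):=\iint\min(q_\tau(x),q_\tau(y))\,p(t,x)p(t,y),\qquad B(t,\tau):=\int x\,\omega_\tau(x)\,p(t,x).
\]
The next lemma uses neither the normalization nor the smallness of $\e$.

\begin{lemma}\label{lem:H}
For $0<t<T$ and $\tau:=T-t$,
\begin{equation}\label{dH}
\Big|\ddt H(t,T-t)\Big|\les Q(t,\tau)+\frac{|B(t,\tau)|^2}\tau\les\frac{H(t,\tau)}\tau.
\end{equation}
\end{lemma}

\begin{proof}
We drop the index $\tau$ and apply \eqref{weak} to $\varphi=4\tau q$. We have $\nabla\varphi=2x(1-q)$ and $\varphi_t+\Delta\varphi=4-8q$. Moreover,
\[
\frac{(\nabla\varphi(x)-\nabla\varphi(y))\cdot(x-y)}{|x-y|^2}=2-q(x)-q(y)-(q(x)-q(y))\frac{|x|^2-|y|^2}{|x-y|^2}.
\]
Since $\int p=1$, it follows that $\ddt H(t,T-t)=2\iint k(x,y)p(x)p(y)$ with
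\[
k(x,y):=(q(x)-q(y))\frac{|x|^2-|y|^2}{|x-y|^2}-q(x)-q(y).
\]
The first inequality in \eqref{dH} is a consequence of the pointwise estimate
\begin{equation}\label{kernel}
k(x,y)=\frac{\omega(x)\omega(y)\,x\cdot y}{2\tau}+O\big(\min(q(x),q(y))\big).
\end{equation}
To prove \eqref{kernel} we may assume, by scaling and symmetry, that $4\tau=1$ and $|y|\le|x|$. Then $q(x)=\omega(x)|x|^2$.

If $|x|\le2|y|$, every term is $O(q(y))$. Indeed, $q(x)\le4q(y)$ and $\omega(x)\omega(y)|x||y|\le2q(y)$, while
\[
0\le(q(x)-q(y))\frac{|x|^2-|y|^2}{|x-y|^2}\le e^{-|y|^2}\frac{(|x|^2-|y|^2)^2}{|x-y|^2}\le9|y|^2e^{-|y|^2}\le9q(y).
\]
If $|x|>2|y|$, then
\[
\frac{|x|^2-|y|^2}{|x-y|^2}=1+\frac{2x\cdot y}{|x|^2}+O\Big(\frac{|y|^2}{|x|^2}\Big).
\]
Since $\omega(x)|y|^2\le q(y)$, this gives $k(x,y)=2\omega(x)\,x\cdot y+O(q(y))$. Inserting the factor $\omega(y)$ costs $O(q(y))$, because $0\le1-\omega(y)\le q(y)$ and $\omega(x)|x||y|\le1$. This proves \eqref{kernel}.

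The second inequality in \eqref{dH} holds because $Q\le H/4\tau$ and $|B|^2\le\int|x|^2\omega^2p\le H$.
\end{proof}

Fix a smooth radial function $0\le\eta\le1$, equal to $1$ on $B_1$ and supported in $\overline{B_2}$. Set
\[
\chi:=\eta^4,\qquad\sigma(t):=\chi u(t),\qquad J(t):=\int x\chi(x)p(t,x)\ud x.
\]

\begin{lemma}\label{lem:apriori}
For $0\le t\le1$ and $0<\tau\le2$,
\begin{equation}\label{apriori}
H(t,\tau)\les\e,\qquad|J(t)|\les\e.
\end{equation}
For $\frac14\le t\le1$ we have $\sigma(t)\in\A$ and
\begin{equation}\label{outer}
8\pi-\int\sigma(t)\les\e,\qquad d^2(u(t),\sigma(t))\les\e,\qquad\sup_{|x|\ge1/2}u(t,x)\les\e.
\end{equation}
\end{lemma}

\begin{proof}
Gronwall's lemma and \eqref{dH} with $T=2$ give $H(t,2-t)\les H(0,2)\le8\e$. The bound on $H$ follows by monotonicity in $\tau$. In particular, the mass of $u(t)$ outside $B_{1/4}$ is $O(\e)$. This gives the first two estimates in \eqref{outer}, and Lemma \ref{lem:reg} with $r=1/4$ gives the third.

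Apply \eqref{weak} to $\varphi=x_j\chi$. Both integrands are bounded, and they vanish when $x,y\in B_1$. Hence $|J'|\les\e$. Finally, $|x|\,|\chi-e^{-|x|^2/4}|\les q_1(x)$, so that \eqref{norm} gives $|J(0)|\les\e$.
\end{proof}

We turn to the energy and the dissipation. From now on, $\E(t):=\E(\sigma(t))$ and $D(t):=D(\sigma(t))$.

\begin{lemma}\label{lem:diff}
We have
\begin{equation}\label{intD}
\int_{1/4}^1D(t)\ud t\les(\e L)^{1/2},
\end{equation}
and, for $\frac14\le t\le1$,
\begin{equation}\label{monE}
\E(1)-\E(t)\les\e L.
\end{equation}
\end{lemma}

\begin{proof}
Let $t\in[\frac14,1]$. By \eqref{outer}, on the annulus $\{1\le|x|\le2\}$ we have
\begin{equation}\label{annulus}
u\les\e,\qquad u|\log u|\les\e L,\qquad|\nabla\Phi_u|+|\Phi_\sigma|+|\nabla\Phi_\sigma|\les1.
\end{equation}

\emph{Step 1: proof of \eqref{intD}.} Equation \eqref{KS} implies
\[
\partial_t\sqrt u=\Div(\nabla\sqrt u-\sqrt u\,\nabla\Phi_u)+4|\nabla u^{1/4}|^2-\tfrac12u^{3/2}.
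\]
Let $S(t):=\int\eta^2\sqrt u$. We multiply the equation by $\eta^2$ and use the identity
\[
\int|\nabla(\eta u^{1/4})|^2=\int\eta^2|\nabla u^{1/4}|^2-\int\sqrt u\,\eta\Delta\eta.
\]
This gives
\[
S'=\frac12D+\int\sqrt u\,\big(\Delta\eta^2+\nabla\eta^2\cdot\nabla\Phi_u+4\eta\Delta\eta\big)-\frac12\int(\eta^2-\eta^6)u^{3/2}.
\]
By \eqref{annulus}, $S'=\frac12D+O(\e^{1/2})$. On the other hand, $S\ge0$, and the Cauchy-Schwarz inequality and \eqref{apriori} give
\[
S^2\le\int_{B_2}(\e+|x|^2)u\ \int_{B_2}\frac{\mathrm dx}{\e+|x|^2}\les\e L.
\]
Integration in time proves \eqref{intD}.

\emph{Step 2: proof of \eqref{monE}.} The function $\widetilde E:=\int\chi u\log u+I(\sigma)$ differs from $E(\sigma)$ by $\int u\chi\log\chi=O(\e)$. Put
\[
\mu:=1+\log u-\Phi_\sigma,\qquad\xi:=\nabla\Phi_u-\nabla\Phi_\sigma.
\]
The field $\xi$ is generated by $(1-\chi)u$, which is $O(\e)$ in $L^1\cap L^\infty$. Hence $\|\xi\|_{L^\infty}\les\e$. Since $\nabla u-u\nabla\Phi_u=u(\nabla\mu-\xi)$,
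\[
\widetilde E'=\int\chi\mu\,u_t=-\int\sigma\nabla\mu\cdot(\nabla\mu-\xi)-\int\mu\nabla\chi\cdot(\nabla u-u\nabla\Phi_u).
\]
The first term on the right is at most $\frac14\int\sigma|\xi|^2\les\e^2$. Because $(1+\log u)\nabla u=\nabla(u\log u)$, the second term equals
\[
\int u\log u\,\Delta\chi-\int u\Div(\Phi_\sigma\nabla\chi)+\int u\mu\,\nabla\chi\cdot\nabla\Phi_u.
\]
This is $O(\e L)$ by \eqref{annulus}, and \eqref{monE} follows.
\end{proof}

\subsection{Proof of \eqref{r1}}

By \eqref{intD} there is $t_0\in[\frac14,1]$ with $D(t_0)\les(\e L)^{1/2}$, and this is below $\delta_0$ for small $\e$. Let $U_{\ell,b}$ be the bubble which Proposition \ref{prop:static} associates with $\sigma(t_0)$. Combining \eqref{HU}, \eqref{Hd}, \eqref{upperE} and \eqref{apriori}, we obtain
\[
\ell^2\log(1+\ell^{-2})\les H_1(\sigma(t_0))+d^2(\sigma(t_0),U_{\ell,b})\les\e+\ell(\e L)^{1/2}.
\]
We claim that $\ell\les(\e/L)^{1/2}$. If $\ell\ge(\e/L)^{1/2}$, the last inequality gives $\ell\log(1+\ell^{-2})\les(\e L)^{1/2}$. Since $\ell\les1$, we first deduce $\ell\les(\e L)^{1/2}$. Then $\log(1+\ell^{-2})\ges L$, and the claim follows.

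The function $\ell\mapsto\ell\log(2+\ell^{-1})$ is increasing, so \eqref{upperE} yields
\[
\E(t_0)\les(\e L)^{1/2}D(t_0)+\e/L\les\e L.
\]
By \eqref{monE}, $\E(1)\les\e L$. Together with \eqref{lowerE} and \eqref{outer}, this proves \eqref{r1}. By scaling, \eqref{fast} now holds at every time at which $\e(t)$ is small enough.\qed

\subsection{Proof of \eqref{r2}}

Let $t\in[1/L,1]$. By \eqref{epsmon}, $\e\le\e(t)\le\e L$. We can thus apply \eqref{fast} at time $t$ and find a bubble $U^t=U_{\ell_t,b_t}$ with
\begin{equation}\label{dt}
d^2(u(t),U^t)\les\e L^2.
\end{equation}
For $t=1$ we take the bubble from \eqref{r1}. We write $P^t:=U^t/8\pi$.

\emph{Step 1: rough bounds.} We claim that
\begin{equation}\label{rough}
\ell_t^2\les\e/L,\qquad|b_t|\les\e L.
\end{equation}
For $\tau=L^{-2}$, estimates \eqref{Hd}, \eqref{apriori} and \eqref{dt} give $H_\tau(U^t)\les\e$. By \eqref{HU},
\[
\ell_t^2\log(1+\tau/\ell_t^2)\les\e.
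\]
The left-hand side is increasing in $\ell_t$. At $\ell_t^2=K\e/L$ it exceeds $K\e/2$, if $K$ is fixed and $\e$ is small. Hence $\ell_t^2\les\e/L$.

At least half of the mass of $U^t$ lies in $\{|x|\ge|b_t|\}$. Therefore $\min(|b_t|^2,\tau)\les H_\tau(U^t)\les\e$, that is, $|b_t|^2\les\e$. By \eqref{Hb} and \eqref{HU} it follows that $H_1(U^t)\les\e$.

On $B_{1/2}(b_t)$ we have $\chi=1$, and $P^t$ is symmetric about $b_t$. So \eqref{tail} gives $\int x\chi P^t=b_t+O(\ell_t^2)$. Moreover,
\[
\Big|J(t)-\int x\chi P^t\Big|\les d(u(t),U^t)\big(H(t,1)+H_1(U^t)\big)^{1/2}\les\e L.
\]
With \eqref{apriori}, this proves \eqref{rough}.

\emph{Step 2: the squared distance is almost conserved.} Let $\tau_0:=L^{-3}$ and $\tau:=1+\tau_0-t$. We estimate $Q$ and $B$ for $t\in[1/L,1]$.

For every measurable set $\Omega$ we have $\int_\Omega p\les\int_\Omega P^t+d^2(u(t),U^t)$. By the layer-cake formula and \eqref{dt},
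\[
Q(t,\tau)=\int_0^1\Big(\int_{\{q_\tau>s\}}p\Big)^2\mathrm ds\les\iint\min(q_\tau(x),q_\tau(y))P^t(x)P^t(y)+\e^2L^4.
\]
Now $q_\tau(x)\le(|x-b_t|^2+|b_t|^2)/2\tau$, and by \eqref{tail}
\[
\iint\min(|x-b_t|^2,|y-b_t|^2)P^t(x)P^t(y)=\int_0^\infty\Big(\frac{\ell_t^2}{\ell_t^2+s}\Big)^2\mathrm ds=\ell_t^2.
\]
Thus \eqref{rough} gives $Q(t,\tau)\les\e/(L\tau)$.

Next, $|x|\,|\omega_\tau-\chi|\les q_\tau$ for $\tau\le2$. For $|x|\le1$ this follows from $0\le1-\omega_\tau\le q_\tau$. For $|x|>1$ the left-hand side is bounded and $q_\tau\ges1$. Hence, by \eqref{apriori},
\[
|B(t,\tau)|\les|J(t)|+H(t,\tau)/\tau\les\e L^3,
\]
so that $|B|^2\les\e/L$.

We now integrate \eqref{dH} with $T=1+\tau_0$. On $[0,1/L]$ we use its second bound and \eqref{apriori}. On $[1/L,1]$ we use its first bound and the estimates just obtained. The result is
\[
|H(1,\tau_0)-H(0,1+\tau_0)|\les\frac\e L+\frac\e L\int_{\tau_0}^2\frac{\mathrm d\tau}\tau\les\e\,\frac{\log L}L.
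\]
Since $4\e\le H(0,1+\tau_0)\le4\e(1+\tau_0)$, we conclude that
\begin{equation}\label{conserved}
H(1,\tau_0)=4\e\Big(1+O\Big(\frac{\log L}L\Big)\Big).
\end{equation}

\emph{Step 3: identification of the scale.} Let $(\ell,b):=(\ell_1,b_1)$. By \eqref{Hd}, \eqref{Hb}, \eqref{r1} and \eqref{rough},
\[
|H(1,\tau_0)^{1/2}-H_{\tau_0}(U_{\ell,0})^{1/2}|\les(\tau_0\e L)^{1/2}+\e L\les\e^{1/2}/L.
\]
Together with \eqref{HU2} and \eqref{conserved}, this gives
\begin{equation}\label{scale}
\ell^2\Big(\log\frac{\tau_0}{\ell^2}+O(1)\Big)=4\e\Big(1+O\Big(\frac{\log L}L\Big)\Big).
\end{equation}
This is impossible if $\ell\le\e$. So $\log(\tau_0/\ell^2)\les L$, and \eqref{scale} implies $\ell^2\ges\e/L$. By \eqref{rough} we have $\ell^2\sim\e/L$, and therefore $\log(\tau_0/\ell^2)=L+O(\log L)$. Inserting this into \eqref{scale} and recalling that $\lambda^2=4\e/L$, we obtain \eqref{r2}.\qed

\section{Long-time behavior}\label{sec:long}

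\begin{proof}[Proof of Theorem \ref{main}]
We keep the normalization of Section \ref{sec:relax}. Estimate \eqref{fast} is \eqref{r1}. By \eqref{r2},
\[
\|U_{\ell,b}-U_{\lambda,0}\|_{L^1}+\lambda^2\|U_{\ell,b}-U_{\lambda,0}\|_{L^\infty}\les\Big|\frac\ell\lambda-1\Big|+\frac{|b|}\lambda\les\frac{\log L}L.
\]
Since $\|u(1)-U_{\ell,b}\|_{L^1}\les(\e L)^{1/2}$, the $L^1$ estimate in \eqref{slow} follows. By scaling, it holds whenever $\e(t)$ is small enough.

For $t\in[\frac12,1]$ we have $\e\le\e(t)\le2\e$ and $\lambda(t)\sim\lambda$. The $L^1$ estimate at time $t$ shows that the mass of $u(t)$ in any ball of radius $c\lambda$ is $O(c^2+\log L/L)$. For a small universal $c$ and small $\e$, this is below $m_1$. Lemma \ref{lem:reg} then gives $u\les\lambda^{-2}$ on $[\frac34,1]\times\R^2$, and hence $|\nabla\Phi_u|\les\lambda^{-1}$ there.

Interior gradient estimates for linear parabolic equations with bounded lower order coefficients, applied at scale $\lambda$, yield $|\nabla u(1)|\les\lambda^{-3}$. For $g:=u(1)-U_{\ell,b}$ we deduce
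\[
\|g\|_{L^\infty}\les\|g\|_{L^1}^{1/3}\|\nabla g\|_{L^\infty}^{2/3}\les(\e L)^{1/6}\lambda^{-2}.
\]
This completes the proof of \eqref{slow}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Put $h(t):=4t\e(t)$ and $h_0(t):=H_t(u_0)$, so that $\lambda^2=h/\log(4t/h)$. Let $p_0:=u_0/8\pi$ and $\gamma(x):=1-q_t(x-a(t))$.

\emph{Step 1: the center.} Since $\e(t)\to0$, formula \eqref{epsmin} shows that $|a(t)|=o(\sqrt t)$. Thus $\gamma\to1$ locally uniformly as $t\to\infty$. As $a=a(t)$ is a maximum point,
\begin{equation}\label{crit}
\int(x-a)\gamma p_0=0.
\end{equation}
If $u_0$ has a finite first moment, dominated convergence gives $a(t)\to\bar x:=\int xp_0$. If the second moment is finite, it also gives $h(t)\to\int|x-\bar x|^2p_0$. In that case
\begin{equation}\label{finitevar}
\lambda^2(t)=\frac{1+o(1)}{8\pi\log t}\int|x-\bar x|^2u_0\ud x.
\end{equation}

Suppose that the second moment is infinite, so that $h_0(t)\to\infty$. Given $\delta\in(0,\frac12)$, choose $R$ with $\int_{B_R}p_0\ge1-\delta$. Since $|x-a|^2\gamma^2\le4tq_t(x-a)$, the part of \eqref{crit} outside $B_R$ has modulus at most $(\delta h)^{1/2}$. For large $t$ it follows that $|a|\le4R+4(\delta h)^{1/2}$. By \eqref{Hb}, $h^{1/2}\le h_0^{1/2}\le h^{1/2}+|a|$. As $\delta$ is arbitrary, $h/h_0\to1$.

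\emph{Step 2: the scale.} By \eqref{epsmon}, $h$ is bounded below for $t\ge1$. Along a sequence of times on which $h/\log t$ is bounded, we have $\log(4t/h)=(1+o(1))\log t$. Along a sequence on which $h/\log t\to\infty$, we have $\lambda\to\infty$. In view of Step 1, $\lambda^2$ and $h_0/\log t$ therefore have the same upper and lower limits in $[0,\infty]$.

For every $K>1$,
\[
K(1-e^{-1/K})\,V\big(\sqrt{4t/K}\big)\le8\pi h_0(t)\le V\big(\sqrt{4t}\big).
\]
Letting $t\to\infty$ and then $K\to\infty$, we see that these limits are also those of $V(R)/(16\pi\log R)$.

\emph{Step 3: conclusion.} By \eqref{slow}, $\|u(t)\|_{L^\infty}=(8+o(1))\lambda^{-2}(t)$, which gives (i).

Again by \eqref{slow}, $u(t)\to U_{\ell,b}$ in $L^1$ if and only if $\lambda(t)\to\ell$ and $a(t)\to b$. By Step 2, $\lambda(t)\to\ell$ is equivalent to $V(R)/\log R\to16\pi\ell^2$. This condition makes the first moment finite, and then $a(t)\to\bar x$. This proves (ii).

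In case (iii), Step 1 and the substitution $s=|x|^2/4t$ give
\[
\e(t)=(1+o(1))\frac A8(4t)^{-\kappa}\int_0^\infty(1-e^{-s})s^{-1-\kappa}\ud s=(1+o(1))\frac{A\,\Gamma(1-\kappa)}{8\kappa}(4t)^{-\kappa}.
\]
Hence $L(t)=(1+o(1))\kappa\log t$, and the formula follows from \eqref{law}.

In case (iv) we have $\e(t)=O(t^{-1}\log t)$, and we conclude by \eqref{fast}.
\end{proof}

\begin{remark}[Sharpness of the fast rate]
For data with finite second moment, \eqref{fast} gives $d^2=O(t^{-1}\log t)$. The power of $t$ cannot be improved. To see this, let $\bar x=0$, $h_\infty:=\int|x|^2p_0$ and $\tau:=t^{1+\delta}$ with $\delta>0$. Lemma \ref{lem:H} gives
\[
H(t,\tau)\le(1+t/\tau)^CH(0,t+\tau)\le(1+o(1))h_\infty.
\]
If $d(u(t),U_{\ell,b})\to0$, then $\ell/\lambda(t)\to1$ by \eqref{slow}. So \eqref{HU}, \eqref{HU2} and \eqref{finitevar} give $H_\tau(U_{\ell,b})\ge(1+\delta+o(1))h_\infty$. By \eqref{Hd}, $\inf_{U\in\K}d^2(u(t),U)\ge ct^{-1-\delta}$ for large $t$, with $c=c(\delta,u_0)>0$. We do not claim that the $L^1$ rate in Corollary \ref{cor}(iv) is optimal.
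\end{remark}

\begin{remark}[Sharpness of the slow rate]
The exponent in the rate $(\log t)^{-1/2}$ of \cite{CF} cannot be improved either. Let $\frac12<\kappa<1$. Take a bounded, radially nonincreasing $u_0$ of mass $8\pi$ which equals $(1+(\log|x|)^{-\kappa})U_{1,0}$ for large $|x|$. Its free energy and its relative entropy with respect to $U_{1,0}$ are finite. Here $a(t)=0$, and
\[
h(t)=\log t+(c_\kappa+o(1))(\log t)^{1-\kappa}\qquad\text{for some }c_\kappa>0.
\]
Hence $\lambda^2(t)=1+(c_\kappa+o(1))(\log t)^{-\kappa}$. By \eqref{slow}, $\|u(t)-U_{1,0}\|_{L^1}$ is exactly of order $(\log t)^{-\kappa}$.
\end{remark}

\end{document}
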